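\documentclass[a4paper,reqno]{amsart}
\usepackage[a4paper,width={16cm},left=2.5cm,bottom=3cm,top=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cof}{cof}
\newcommand{\Sym}{\mathrm{Sym}^+}

\begin{document}
\title[Global minimizers of the vectorial Bernoulli problem]
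{A classification of the global minimizers of the vectorial Bernoulli problem in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Lipschitz global minimizers of the vectorial Bernoulli free boundary problem in $\R^3$, for any number of components and with no assumption on their sign, on their homogeneity or on their zero set. Apart from affine maps, they are exactly the gradients of the global solutions of the obstacle problem, up to an isometry of the target. In particular, a zero set with interior is a half-space, a slab, an ellipsoid, a paraboloid, or a cylinder over an ellipse or a parabola. This determines all the profiles that the free boundary of a minimizer in $\R^3$ can have near a two-phase singular point.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

Given $k\ge1$, $\Lambda>0$ and an open set $D\subset\R^d$, the vectorial Bernoulli functional is
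\[
J_\Lambda(U,D):=\int_D|\nabla U|^2\,dx+\Lambda|\Omega_U\cap D|,\qquad \Omega_U:=\{U\neq0\},\qquad U\in H^1(D,\R^k).
\]
We call $U$ a \emph{minimizer} in $D$ if no function in $U+H^1_0(D,\R^k)$ has smaller energy, and a \emph{global minimizer} if it is a minimizer in every ball of $\R^d$. For a matrix $A$ we write
\[
\|A\|_*:=\Tr\sqrt{A^TA}=\max\{\Tr(PA):\ P\text{ has operator norm at most }1\}.
\]
Siclari and Velichkov proved in \cite{SV2} that a non-zero linear map $Ax$ is a global minimizer if and only if $\|A\|_*\ge\sqrt\Lambda$. They obtained this threshold by solving a measure constrained problem with a linear datum of rank $d$. Its solution turned out to be, up to a linear map, the gradient of a solution of the global obstacle problem
\begin{equation}\label{prob_obs}
\Delta w=\chi_{\{w>0\}},\qquad w\ge0\qquad\text{in }\R^d,
\end{equation}
with an ellipsoid as coincidence set. In this paper we show that, in dimension three, the obstacle problem accounts for all the Lipschitz global minimizers which are not affine.

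\begin{theorem}\label{theo_main_1}
Let $k\ge1$ and $\Lambda>0$. A Lipschitz function $U:\R^3\to\R^k$ is a global minimizer of $J_\Lambda$ if and only if one of the following holds:
\begin{enumerate}[\quad\rm(i)]
\item $U(x)=Ax+b$, with $\|A\|_*\ge\sqrt\Lambda$;
\item $U=\sqrt\Lambda\,O\nabla w$, where $w$ solves \eqref{prob_obs} in $\R^3$ and the matrix $O\in\R^{k,3}$ is an isometry on the linear span of the values of $\nabla w$.
\end{enumerate}
\end{theorem}

The solutions of \eqref{prob_obs} are convex. By a theorem of Eberle, Figalli and Weiss \cite[Theorem 1.1]{EFW}, if $w\not\equiv0$ and $\{w=0\}$ has interior points, then this set is a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid. Thus Theorem \ref{theo_main_1} has the following geometric form.

\begin{theorem}\label{theo_main_2}
Let $U:\R^3\to\R^k$ be a Lipschitz global minimizer of $J_\Lambda$ which is not affine. Then $\{U=0\}$ is a half-space, a slab, an ellipsoid, an elliptic paraboloid, or a cylinder over an ellipse or over a parabola. In particular, it is convex.
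\end{theorem}

\noindent\underline{\it About the growth.} Every limit of rescalings of a minimizer at free boundary points is Lipschitz on the whole space. Some growth condition is also necessary: by the inequality $\int(\dive V)^2\le\int|\nabla V|^2$ for compactly supported $V$, every harmonic map $U:\R^3\to\R^3$ with $\dive U\equiv\sqrt\Lambda$ is a global minimizer.\medskip

\noindent\underline{\it About the dimension.} Theorem \ref{theo_main_1} is false in $\R^d$ for $d\ge7$, because of the one-phase singular cone of \cite{DJ}. According to \cite{OAI}, there are no such cones for $d\le6$. Our proof is specific to $\R^3$, and we leave the dimensions $4$, $5$ and $6$ open.

\subsection{Applications to the two-phase singular set}
The study of the vectorial problem began in \cite{CSY,KL,MTV1}, motivated in part by spectral shape optimization; see the survey \cite{TV}. By \cite{MTV2} and \cite{CJK}, the free boundary of a minimizer in $D\subset\R^3$ is the union of a smooth part $\mathrm{Reg}(\partial\Omega_U)$ and of the set $\mathrm{Sing}_2(\partial\Omega_U)$ of the points at which $\Omega_U$ has density one. This set is rectifiable \cite{DESV}, and the blow-ups at its points are the linear maps studied in \cite{SV1,SV2}. The interior of $\{U=0\}$ disappears in such a blow-up. To see the shape of the free boundary near a singular point one has to move the center of the rescalings
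\[
U_{z,r}(x):=r^{-1}U(z+rx),
\]
and then the limits are no longer homogeneous. Theorem \ref{theo_main_1} identifies all of them.

\begin{theorem}\label{theo_local}
Let $U$ be a minimizer of $J_\Lambda$ in $D\subset\R^3$, and let $z_j\in\partial\Omega_U$ converge to $z_0\in D$.
\begin{enumerate}[\quad\rm(i)]
\item For any $r_j\to0$, a subsequence of $U_{z_j,r_j}$ converges to one of the functions in Theorem \ref{theo_main_1}, and the zero sets converge locally in measure to a convex set.
\item If $z_j\in\mathrm{Reg}(\partial\Omega_U)$ and $z_0\in\mathrm{Sing}_2(\partial\Omega_U)$, then there are $r_j\to0$ such that, up to a subsequence, the zero sets of $U_{z_j,r_j}$ converge locally smoothly to a slab, an ellipsoid, an elliptic paraboloid, or a cylinder over an ellipse or a parabola.
\end{enumerate}
\end{theorem}
\begin{proof}
We use the facts recalled in Section \ref{sec_prel}. Claim (i) follows from (P2) and Theorem \ref{theo_main_1}. For (ii), the Weiss energy satisfies $W(z_j,0^+)=1/2$ and $W(z_j,r)\to W(z_0,r)\ge1$ for every small $r>0$. So there are $r_j\to0$ with $W(z_j,r_j)=3/4$. The limit is neither linear nor a half-space solution, and we conclude by Theorem \ref{theo_main_2} and (P4).
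\end{proof}

\subsection{Connection with earlier work and ideas of the proof}
For the one-phase problem in $\R^3$, the classification of global minimizers reduces to that of cones \cite{CJK}, and it has been extended to stable solutions in \cite{CFFS}. In the vectorial case the cones do not decide the question, since many different solutions have a linear blow-down $Ax$. The rigidity theorem of \cite{SV2} concerns matrices of full rank, for which the zero set is bounded and $U-Ax$ has finite energy. The new cases here are the ranks one and two. For them the zero set may be unbounded and the energy infinite. The convexity and the comparison principle used in \cite{EFW} are not available either.

We show that $\|\nabla U\|_*\le\sqrt\Lambda$ for every non-affine Lipschitz global minimizer, and that equality in $\Omega_U$ characterizes the gradients of solutions of \eqref{prob_obs}. To obtain equality, we test the second variation with the polar decomposition of $\nabla U$. The resulting Proposition \ref{prop_stab} is an analogue of Schoen's inequality for stable minimal hypersurfaces \cite{SS}, and the idea that stability forces a calibration is modelled on Micallef's theorem \cite{Mic}. It remains to prove that a suitable excess grows at most like $R^2$ in $B_R$, while a priori it is only $o(R^3)$.

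In rank one, we find that the linearized problem is the segregation problem for the square root of the Laplacian studied in \cite{TVZ,DTe}. One density is the thickness of the zero set, and the other is the component of $U$ transversal to the blow-down. We prove that its global minimizers in $\R^3_+$ grow at most like $|x|^{1/2}$. In rank two, we show that the excess concentrates on a line and that its density along this line is constant.

\subsection*{Organization of the paper}
In Section \ref{sec_prel} we prove the gradient bound and discuss its equality case. Section \ref{sec_stab} contains the stability inequality, and Section \ref{sec_seg} deals with the segregation problem. The ranks one and two are treated in Sections \ref{sec_rk1} and \ref{sec_rk2}. In Section \ref{sec_rig} we prove Theorem \ref{theo_main_1}.

\section{A sharp gradient bound}\label{sec_prel}

From now on $d=3$ and, after dividing $U$ by $\sqrt\Lambda$, also $\Lambda=1$. We write $\Omega=\Omega_U$, $K=\{U=0\}$ and $U_r=U_{0,r}$. The rows of $\nabla U$ are the gradients of the components of $U$. We denote by $|\cdot|$ the Euclidean norm of vectors and matrices, and by $\med(a,b,c)$ the middle one of three numbers. We use the following known properties of minimizers. For (P1)--(P3) see \cite{MTV1}, \cite[Section 2]{MTV2}, \cite{CJK} and \cite{SV2}; for (P4) see \cite{DTo,MTV2}; (P5) is the monotonicity formula of \cite{ACF}.

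\begin{enumerate}[(P1)]
\item $U$ is locally Lipschitz and harmonic in $\Omega$, and $\sup_{B_r(x)}|U|\ge cr$ for $x\in\overline\Omega$. The matrix
$T:=2\nabla U^T\nabla U-(|\nabla U|^2+\chi_\Omega)\mathrm{Id}$ is divergence free.
\item If uniformly Lipschitz minimizers $U_j$ converge locally uniformly to $U$, then $U$ is a minimizer, $U_j\to U$ in $H^1_{loc}$ and $\chi_{\Omega_{U_j}}\to\chi_{\Omega_U}$ in $L^1_{loc}$.
\item For $z\in\partial\Omega$, the Weiss energy $W(z,r):=|B_r|^{-1}\big(J_1(U,B_r(z))-\frac1r\int_{\partial B_r(z)}|U|^2\big)$ satisfies, as a consequence of (P1),
\begin{equation}\label{eq_weiss}
|B_1|\,\partial_rW(z,r)=\frac2{r^5}\int_{\partial B_r(z)}|\nabla U\,(x-z)-U|^2 .
\end{equation}
The non-zero one-homogeneous minimizers in $\R^3$ are the \emph{half-space solutions} $\xi(x\cdot\nu)^+$ with $|\xi|=|\nu|=1$, for which $W=1/2$, and the linear maps $Ax$ with $\|A\|_*\ge1$, for which $W=1$.
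\item If $U$ is uniformly close to a half-space solution in $B_1$, then in $B_{1/2}$ the free boundary is a smooth graph and $U$ is smooth up to it, with uniform estimates.
\item For $z\in K$ and $\sigma\in\R^k$, the function
$r\mapsto r^{-4}\prod_\pm\int_{B_r(z)}|\nabla(\sigma\cdot U)^\pm|^2|x-z|^{-1}dx$
is non-decreasing. For $U=Ax$ it is a fixed positive multiple of $|A^T\sigma|^4$.
\end{enumerate}
Moreover, if $\bar U$ is the harmonic extension of $U$ in a ball $B$, minimality gives
\begin{equation}\label{eq_harm}
\int_B|\nabla(U-\bar U)|^2\le|K\cap B|.
\end{equation}

\begin{definition}
A Lipschitz global minimizer $U$ with $0\in\partial\Omega$ is \emph{proper} if it is neither linear nor a half-space solution. Its \emph{blow-downs} are the limits of $U_{R_j}$ with $R_j\to\infty$.
\end{definition}

By (P3), a proper minimizer has $W(z,0^+)=1/2$ and $W(z,\infty)=1$ for every $z\in\partial\Omega$. Hence its blow-downs are linear, $\Omega$ is smooth, and
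\[
\nabla U=\xi\otimes\nu\quad\text{on }\partial\Omega,
\]
where $\nu$ is the unit normal pointing into $\Omega$ and $\xi:=\partial_\nu U$ is a unit vector.

\begin{lemma}\label{lemma_bound}
If $U$ is proper, then $\|\nabla U\|_*\le1$. In particular, $\|A\|_*=1$ for every blow-down $Ax$.
\end{lemma}
\begin{proof}
\emph{Step 1. Rescalings $U_{z,r}$ with $z\in\partial\Omega$ cannot converge to a linear map $Ax$ with $\|A\|_*>1$.} Fix $\kappa>0$ with $\|A\|_*>1+3\kappa$ and let $\lambda^3=(1+\kappa)^{-1}$. For a rescaling close to $Ax$, still called $U$, set
\[
A_r=\fint_{B_r}\nabla U,\qquad E(r)^2=\fint_{B_r}|\nabla U-A_r|^2,\qquad m(r)=\fint_{B_r}\chi_K .
\]
Let $\bar U$ be the harmonic extension in $B_r$, so that $A_r=\nabla\bar U(0)$. By \eqref{eq_harm} and the decay of harmonic functions,
\begin{equation}\label{eq_iter}
E(\lambda r)\le\lambda E(r)+C\sqrt{m(r)},\qquad|A_{\lambda r}-A_r|\le C\sqrt{m(r)} .
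\end{equation}
Suppose that $\|A_r\|_*\ge1+2\kappa$ and that $E(r)$ is small in terms of $\kappa$. Then $\dive(P\bar U)\ge1+\kappa$ in $B_{\lambda r}$ for some contraction $P$. Since $\nabla U=0$ a.e.\ in $K$,
\[
(1+\kappa)^2|K\cap B_{\lambda r}|\le\int_{B_r}\big(\dive P(\bar U-U)\big)^2\le\int_{B_r}|\nabla(\bar U-U)|^2\le|K\cap B_r|,
\]
that is, $m(\lambda r)\le m(r)/(1+\kappa)$. By (P2), $E(1)$ and $m(1)$ are as small as we like, so \eqref{eq_iter} allows us to iterate forever. Then $m(r)\to0$, while $K$ has density $1/2$ at the origin.

\emph{Step 2.} Suppose that $L:=\sup_\Omega\|\nabla U\|_*>1$. Take $x_j\in\Omega$ with $\|\nabla U(x_j)\|_*\to L$, let $z_j\in\partial\Omega$ be a nearest point to $x_j$, and let $U^*$ be a limit of $U_{z_j,|x_j-z_j|}$. It is harmonic in a unit ball $B$ with $0\in\partial B$. For a suitable contraction $P$, the harmonic function $\Tr(P\nabla U^*)\le L$ takes the value $L$ at the center, hence in all of $B$. A blow-up of $U^*$ at $0$ is therefore a linear map with $\|A\|_*\ge L$. By a diagonal argument this contradicts Step 1.
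\end{proof}

The next lemma uses (P5) in the same way as \cite{DESV} and \cite{EFW}.

\begin{lemma}\label{lemma_red}
Let $U$ be proper. The matrix $AA^T$ is the same for all the blow-downs $Ax$. If $n$ is its rank then, after an orthogonal change of coordinates in $\R^k$ and after adding or removing zero components,
\[
U=(u_1,\dots,u_n,v),\qquad v\ge0,\qquad v(x)=o(|x|)\ \text{ as }|x|\to\infty .
\]
\end{lemma}
We call $n$ the \emph{rank} of $U$. Zero components do not affect minimality. Note that $v$ is subharmonic.
\begin{proof}
The limit as $r\to\infty$ in (P5) determines $|A^T\sigma|$ for every $\sigma$. If $A^T\sigma=0$, then the function in (P5) vanishes identically, so $\sigma\cdot U$ does not change sign. Finally, a linear space of functions none of which changes sign has dimension at most one.
\end{proof}

\begin{lemma}\label{lemma_equality}
Let $U$ be proper and suppose that $\|\nabla U\|_*$ is locally constant in $\Omega$. Then there are a solution $w$ of \eqref{prob_obs} and a contraction $O\in\R^{k,3}$ such that $U=O\nabla w$ and $\nabla w=O^TU$.
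\end{lemma}
\begin{proof}
By the boundary condition, $\|\nabla U\|_*\equiv1$ in $\Omega$. Let $\Omega_0$ be a component of $\Omega$, and let $P$ be a contraction with $\Tr(P\nabla U)=1$ at one point of $\Omega_0$. By the maximum principle this holds in all of $\Omega_0$. If $\nabla U=\sum\sigma_i\,p_i\otimes q_i$ is a singular value decomposition, it follows that $Pp_i=q_i$ and $P^Tq_i=p_i$ whenever $\sigma_i>0$. Thus
\begin{equation}\label{eq_equality}
P\nabla U=\sqrt{\nabla U^T\nabla U},\qquad P^TP\,\nabla U=\nabla U\qquad\text{in }\Omega_0 .
\end{equation}
Since $U=0$ on $\partial\Omega_0$, we get $U=P^TPU$ in $\Omega_0$. The Lipschitz field $\chi_{\Omega_0}PU$ has a symmetric non-negative gradient. So it equals $\nabla w$, with $w$ convex, $\Delta w=\chi_{\Omega_0}$ and $\{\nabla w=0\}=\R^3\setminus\Omega_0$. If we normalize $\min w=0$, then $w$ solves \eqref{prob_obs}. When $\Omega$ is connected we conclude with $O=P^T$.

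Otherwise, since each component has a convex complement, $\Omega$ consists of two parallel half-spaces, and $U$ is a translated half-space solution in each of them. As the blow-downs are linear, in suitable coordinates $U=\xi\,\partial_1w$ with $w=\frac12\big((|x_1|-b)^+\big)^2$ and $\xi$ a constant unit vector.
\end{proof}

\section{A stability inequality}\label{sec_stab}

In this section $U:\R^3\to\R^3$ is proper. By Lemma \ref{lemma_red} this covers the ranks one and two. In $\Omega$ we set
\[
M:=\nabla U,\qquad S:=\sqrt{M^TM},\qquad\tilde S:=\sqrt{MM^T},\qquad
\G:=\sum_{j=1}^3\Big((\dive Se_j)^2+|\curl Se_j|^2\Big).
\]
The map $M\mapsto\sqrt{M^TM}$ is Lipschitz \cite{AY}, so $S$ and $\tilde S$ are locally Lipschitz in $\overline\Omega$. The function $\G$ does not depend on the choice of orthonormal coordinates. Since $\partial_j\Tr S=\sum_i\partial_iS_{ij}+\sum_i(\partial_jS_{ii}-\partial_iS_{ji})$, we have
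\begin{equation}\label{eq_trace}
\big|\nabla\|\nabla U\|_*\big|^2\le C\G .
\end{equation}
In view of Lemma \ref{lemma_equality}, our goal is to prove that $\G\equiv0$. Let $\Sym$ be the set of the symmetric non-negative $3\times3$ matrices.

\begin{proposition}\label{prop_stab}
There is an absolute constant $C$ such that, for every Lipschitz function $\eta$ with compact support in $\R^3$,
\[
\int_\Omega\G\,\eta^2\le C\int_\Omega\dist(\nabla U,\Sym)^2\,|\nabla\eta|^2 .
\]
\end{proposition}
\begin{proof}
Let $H=\dive\nu$ be the mean curvature of $\partial\Omega$, so that $\partial_\nu|\nabla U|^2=-2H$, and let
\[
Q(\Phi,\Phi'):=\int_\Omega\nabla\Phi\cdot\nabla\Phi'-\int_{\partial\Omega}H\,\Phi\cdot\Phi',\qquad Q(\Phi):=Q(\Phi,\Phi).
\]
For matrix fields we sum over the columns. By approximation we may assume that $\eta$ is smooth, and it is enough to carry out the first two steps for smooth fields.

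\emph{Step 1. If $\Phi$ has compact support and $\Phi=\phi\,\xi$ on $\partial\Omega$, then $Q(\Phi)\ge0$ and $Q(\partial_jU,\Phi)=0$.} This is the vectorial form of the second variation in \cite{CJK}. Take $X\in C_c^\infty(\R^3,\R^3)$ with $X=-\phi\nu$ on $\partial\Omega$, and let $\Theta_s$ be its flow. The function $U^s=(U+s(\Phi+\nabla U\,X))\circ\Theta_s^{-1}$ vanishes on the boundary of $\Omega_s=\Theta_s(\Omega)$, and we extend it by zero. Thus, for large $R$, $j(s)=\int_{\Omega_s\cap B_R}(|\nabla U^s|^2+1)$ is minimal at $s=0$. We have
\[
j'(s)=-2\int_{\Omega_s}\partial_sU^s\cdot\Delta U^s-\int_{\partial\Omega_s}(1-|\nabla U^s|^2)\,X\cdot\nu_s .
\]
At $s=0$ both $\Delta U^s$ and $1-|\nabla U^s|^2$ vanish, and $\partial_sU^s=\Phi$. Hence
\[
0\le j''(0)=-2\int_\Omega\Phi\cdot\Delta\Phi-2\int_{\partial\Omega}\phi\,(\xi\cdot\partial_\nu\Phi+H\phi)=2Q(\Phi).
\]
The second claim follows from $\xi\cdot\partial_\nu\partial_jU=\frac12\partial_j|\nabla U|^2=-H\,\xi\cdot\partial_jU$ on $\partial\Omega$.

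\emph{Step 2. If $\Psi$ has compact support and is parallel to $\nu$ on $\partial\Omega$, then}
\begin{equation}\label{eq_gaffney}
Q(\Psi)=\int_\Omega(\dive\Psi)^2+|\curl\Psi|^2 .
\end{equation}
This is Gaffney's identity, obtained by integrating the divergence of $(\Psi\cdot\nabla)\Psi-\Psi\dive\Psi$. In particular $Q(\nabla u,\Psi)=0$ for every component $u$ of $U$.

\emph{Step 3. The test fields.} On $\partial\Omega$ we have $\tilde S=\xi\otimes\xi$ and $S=\nu\otimes\nu$. So Step 1 applies to the columns of $\Phi=\eta(\tilde S-M)$, and Step 2 to those of $\Psi=\eta(S-M^T)$. We use the identities
\[
Q(\eta Y)=\int_\Omega|Y|^2|\nabla\eta|^2+Q(Y,\eta^2Y),\qquad Q(M,\eta^2M)=Q(M,\eta^2\tilde S)=0,\qquad|\tilde S|=|M| .
\]
They give
\[
Q(\Phi)=\int_\Omega|\tilde S-M|^2|\nabla\eta|^2+\eta^2\big(|\nabla\tilde S|^2-|\nabla M|^2\big)-\sum_l\partial_l(\eta^2)\big(\partial_l\tilde S:M-\tilde S:\partial_lM\big),
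\]
and the same formula holds for $Q(\Psi)$, with $S$ and $M^T$ in place of $\tilde S$ and $M$. Adding them,
\begin{equation}\label{eq_sum}
Q(\Phi)+Q(\Psi)=\int_\Omega\mathcal R^2|\nabla\eta|^2-\Gamma\eta^2-2\eta\,\nabla\eta\cdot\mathcal J,
\end{equation}
where
\begin{gather*}
\mathcal R^2=|\tilde S-M|^2+|S-M|^2,\qquad\Gamma=2|\nabla M|^2-|\nabla S|^2-|\nabla\tilde S|^2,\\
\mathcal J_l=\partial_l(S+\tilde S):M-(S+\tilde S):\partial_lM .
\end{gather*}

\emph{Step 4. We have $\Gamma\ge0$ and $|\mathcal J|^2\le\Gamma\mathcal R^2$ almost everywhere.} The first claim is the infinitesimal form of the inequality of \cite{AY}. Since $M$ is analytic, its rank is constant near almost every point. At such a point write $M=O_1\Sigma O_2^T$, with $O_1,O_2$ orthogonal and $\Sigma=\diag(\sigma_i)\ge0$. For a fixed $l$ put
\[
N=O_1^T\partial_lM\,O_2,\qquad X=O_2^T\partial_lS\,O_2,\qquad\tilde X=O_1^T\partial_l\tilde S\,O_1,\qquad R=O_1^TO_2,
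\]
and split $N=s+a$ into its symmetric and antisymmetric parts. If $\sigma_i=\sigma_j=0$, the $ij$ entries of $N$, $X$ and $\tilde X$ vanish because the rank is constant; we omit these pairs from the sums. For the other pairs, differentiating $S^2=M^TM$ and $\tilde S^2=MM^T$ gives
\[
X_{ij}=s_{ij}+\frac{\sigma_i-\sigma_j}{\sigma_i+\sigma_j}a_{ij},\qquad\tilde X_{ij}=s_{ij}-\frac{\sigma_i-\sigma_j}{\sigma_i+\sigma_j}a_{ij}.
\]
Therefore the contribution $\Gamma_l$ of the $l$-th derivatives to $\Gamma$, and $\mathcal J_l$, are
\[
\Gamma_l=\sum_{i,j}\frac{8\sigma_i\sigma_j}{(\sigma_i+\sigma_j)^2}a_{ij}^2,\qquad
\mathcal J_l=R:(\tilde X\Sigma+\Sigma X-\Sigma N-N\Sigma)=-\sum_{i\ne j}\frac{4\sigma_i\sigma_j}{\sigma_i+\sigma_j}a_{ij}R_{ij}.
\]
Moreover $\mathcal R^2=|\Sigma(\mathrm{Id}-R^T)|^2+|(\mathrm{Id}-R^T)\Sigma|^2\ge2\sum_{i\ne j}\sigma_i\sigma_jR_{ij}^2$. The Cauchy--Schwarz inequality gives $\mathcal J_l^2\le\Gamma_l\mathcal R^2$.

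\emph{Conclusion.} By \eqref{eq_sum} and Steps 1 and 4, $Q(\Psi)\le2\int_\Omega\mathcal R^2|\nabla\eta|^2$. The columns of $M^T$ are divergence free and curl free, so \eqref{eq_gaffney} yields $\int_\Omega\G\eta^2\le C\int_\Omega\mathcal R^2|\nabla\eta|^2$. Finally, $\mathcal R$ is a Lipschitz function of $M$ which vanishes on $\Sym$.
\end{proof}

\section{A Liouville theorem for a segregation problem}\label{sec_seg}

In this section and in the next one we write $x=(y,t)\in\R^2\times\R$. We denote by $\R^3_+$, $B_R^+$ and $\Sp^2_+$ the parts of $\R^3$, $B_R$ and $\partial B_1$ where $t>0$. A \emph{segregated pair} is a pair $f=(f_1,f_2)$ of non-negative functions, belonging to $H^1\cap L^\infty(B_R^+)$ for every $R$, whose traces satisfy $f_1f_2=0$ on $\{t=0\}$. It is \emph{minimizing} if, for every $R$, it has the least Dirichlet energy in $B_R^+$ among the segregated pairs which agree with it outside $B_R$. The components of a minimizing pair are harmonic. Since lowering them is admissible, their even extensions are subharmonic.

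\begin{proposition}\label{prop_seg}
There is a constant $C$ such that every minimizing pair with polynomial growth satisfies
\[
\sup_{B_L^+}|f|\le CL^{1/2}\sup_{B_1^+}|f|\qquad\text{for every }L\ge1 .
\]
\end{proposition}

For a harmonic function $\rho$ we write $\nabla_y\rho=c\,(\cos\psi,\sin\psi)$ with $c\ge0$. We set $\mathcal A(\rho):=c^2|\nabla\psi|^2$ where $c>0$, and $\mathcal A(\rho):=0$ elsewhere. The first lemma is an inequality of Sternberg--Zumbrun type \cite{SZ}. As in \cite{SaV} we compare $f$ with its local translations, so that no regularity of the interface is needed.

\begin{lemma}\label{lemma_SZ}
If $f$ is minimizing and $\eta\in C^\infty_c(\R^3)$, then
\[
\int_{\R^3_+}\big(\mathcal A(f_1)+\mathcal A(f_2)\big)\eta^2\le\int_{\R^3_+}|\nabla_yf|^2|\nabla\eta|^2 .
\]
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the Dirichlet energy in a large half-ball. For small $s$ and $\varphi\in\R/2\pi\mathbb Z$ set $e=(\cos\varphi,\sin\varphi,0)$ and $f^\varphi=f\circ(\mathrm{id}+s\eta e)^{-1}$. A change of variables gives
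\[
\mathcal E(f^\varphi)=\int|\nabla f|^2(1+s\partial_e\eta)-2s\,\partial_ef\cdot\nabla f\,\nabla\eta+\frac{s^2|\partial_ef|^2|\nabla\eta|^2}{1+s\partial_e\eta},
\]
and so
\begin{equation}\label{eq_average}
\fint\mathcal E(f^\varphi)\,d\varphi=\mathcal E(f)+\frac{s^2}2\int|\nabla_yf|^2|\nabla\eta|^2+O(s^3).
\end{equation}
For fixed $x$, let $f_1^*(x,\cdot)$ be the non-decreasing rearrangement on $(0,1)$ of $\varphi\mapsto f_1^\varphi(x)$, and let $f_2^*(x,\cdot)$ be the non-increasing one of $\varphi\mapsto f_2^\varphi(x)$. Rearrangement is a contraction in $L^2$. Hence it commutes with traces and, for a.e.\ $x$,
\begin{equation}\label{eq_PS}
\int_0^1|\nabla f_i^*(x,q)|^2dq\le\fint|\nabla f_i^\varphi(x)|^2d\varphi .
\end{equation}
On $\{t=0\}$ the sets $\{\varphi:f_i^\varphi(x)>0\}$, $i=1,2$, are disjoint, so $f_1^*f_2^*=0$ there. Thus $f^*(\cdot,q)$ is a competitor for a.e.\ $q$, and $\mathcal E(f)\le\int_0^1\mathcal E(f^*(\cdot,q))\,dq$.

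We now improve \eqref{eq_PS} on a compact subset of $\{t>0,\ \nabla_yf_i\ne0\}$. There $f_i^\varphi=f_i+sG(x,\varphi)$, with $G\to-\eta c\cos(\varphi-\psi)$ in $C^1$ as $s\to0$. The function $\hat G(x,\varphi)=G(x,\varphi+\psi(x))$ has the same rearrangement and the same mean in $\varphi$ as $G$. Applying \eqref{eq_PS} to $f_i+s\hat G$, we get
\[
\int_0^1|\nabla f_i^*|^2dq-\fint|\nabla f_i^\varphi|^2d\varphi\le s^2\fint\big(|\nabla\hat G|^2-|\nabla G|^2\big)d\varphi=-\frac{s^2}2\eta^2\mathcal A(f_i)+o(s^2).
\]
We combine this with \eqref{eq_average}, let $s\to0$, and then enlarge the compact sets.
\end{proof}

The second lemma shows that homogeneous functions of degree between $1/2$ and $1$ violate this inequality.

\begin{lemma}\label{lemma_cone}
Let $\rho\not\equiv0$ be non-negative and harmonic in $\R^3_+$, homogeneous of degree $\gamma\in(\frac12,1)$, and in $H^1\cap L^\infty(B_1^+)$. Suppose that $\int_{\R^3_+}\nabla\rho\cdot\nabla(\phi\rho)=0$ for every $\phi\in C_c^1(\R^3)$. Then
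\[
\int_{\Sp^2_+}\mathcal A(\rho)>\Big(\gamma-\frac12\Big)^2\int_{\Sp^2_+}|\nabla_y\rho|^2 .
\]
\end{lemma}
\begin{proof}
Set $\tau=\gamma-\frac12$, $\delta=1-\gamma$ and $p=\partial_t\rho$. Neither $c$ nor $p$ vanishes identically, so $\{c=0\}$ is negligible. Outside this set we use the frame $n=(\cos\psi,\sin\psi,0)$, $\ell=(-\sin\psi,\cos\psi,0)$, $e_t$, and subscripts on scalar functions denote derivatives in these directions. Let $a=x\cdot n$ and $b=x\cdot\ell$. The components of $\omega:=x\times\nabla\psi$ in this frame are
\[
\omega^1=b\psi_t-t\psi_\ell,\qquad\omega^2=t\psi_n-a\psi_t,\qquad\omega^3=a\psi_\ell-b\psi_n .
\]
Since $\psi$ is $0$-homogeneous, $|\omega|=|\nabla\psi|$ on $\Sp^2_+$. The Hessian of $\rho$ is symmetric and traceless, that is,
\[
c_\ell=c\psi_n,\qquad p_\ell=c\psi_t,\qquad p_n=c_t,\qquad c_n+c\psi_\ell+p_t=0 .
\]
Also $x\cdot\nabla c=-\delta c$ and $x\cdot\nabla p=-\delta p$. Consider the field $Y:=ae_t-tn$, which is tangent to the spheres. These relations give
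\begin{gather*}
\dive Y=\omega^1,\qquad Y\cdot\nabla c=-\delta p-c\,\omega^1,\qquad Y\cdot\nabla p=\delta c-c\,\omega^3,\\
Y\cdot\nabla a=-t-b\,\omega^2,\qquad Y\cdot\nabla t=a .
\end{gather*}
Let $\vartheta\in(0,\pi)$ be the argument of $a+it$ and let $\lambda=\tan(\vartheta/2)=(\sqrt{a^2+t^2}-a)/t$. Using $x\cdot\omega=0$ we find
\[
Y\cdot\nabla\lambda=\tfrac12(1+\lambda^2)-\lambda(\omega^1\cos\vartheta+\omega^3\sin\vartheta).
\]
Since $\lambda(1+\cos\vartheta)=\sin\vartheta$ and $\lambda\sin\vartheta=1-\cos\vartheta$, it follows that
\begin{align*}
\dive(\lambda c^2Y)&=\tfrac12(1+\lambda^2)c^2-2\delta\lambda cp-c^2\big(\omega^1\sin\vartheta+\omega^3(1-\cos\vartheta)\big),\\
\dive(cpY)&=\delta(c^2-p^2)-c^2\omega^3 .
\end{align*}
The field $\mathcal V:=(\lambda c-p)\,cY$ is locally Lipschitz in $\R^3_+$, because $ac=y\cdot\nabla_y\rho$ and $cn=\nabla_y\rho$ are smooth. On $\Sp^2_+$ it satisfies
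\begin{equation}\label{eq_divV}
\begin{aligned}
\dive\mathcal V&=\tau c^2+2\tau\delta p^2+\tfrac12(\lambda c-2\delta p)^2-c^2(\omega^1\sin\vartheta-\omega^3\cos\vartheta)\\
&\ge\tau c^2+2\tau\delta p^2-c^2|\nabla\psi| .
\end{aligned}
\end{equation}
By the divergence theorem on the sphere, with $\varphi$ the longitude,
\[
\int_{\Sp^2_+\cap\{t>s\}}\dive\mathcal V=\int_{\Sp^2_+\cap\{t=s\}}(acp-a\lambda c^2)\,d\varphi .
\]
By homogeneity $ac=\gamma\rho-tp$, so $acp\le\gamma\rho p$. Where $a<0$ we have $|a|c\le t|p|$, because $\rho\ge0$, and $\lambda\le1+2|a|/t$. So the integrand is at most $\gamma\rho p+3t|\nabla\rho|^2$. By assumption, the homogeneous field $\rho\nabla\rho$ has locally integrable divergence and no flux through $\{t=0\}$. Hence its flux through the circle $\{t=s\}$, which is $\int\rho(p-\gamma s\rho)\,d\varphi$, tends to zero with $s$. Moreover $s\int_{\{t=s\}}|\nabla\rho|^2d\varphi\to0$ along a sequence $s\to0$. Thus \eqref{eq_divV} yields
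\[
\int_{\Sp^2_+}c^2|\nabla\psi|\ge\int_{\Sp^2_+}\tau c^2+2\tau\delta p^2>\tau\int_{\Sp^2_+}c^2,
\]
and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_seg}]
We first check compactness. Let $f^j$ be minimizing and locally uniformly bounded. By subharmonicity a subsequence converges to a segregated pair $f$, weakly in $H^1(B_R^+)$ for every $R$. Let $\tilde f$ be a competitor for $f$ in $B_r$. Take radial functions $\psi_1,\psi_2$ growing linearly from $0$ to a large constant, on $[r,r+\delta]$ and on $[r+\delta,r+2\delta]$ respectively. The pair $\med(\tilde f-\psi_1,f^j,\tilde f+\psi_2)$, defined componentwise, is at most $\tilde f$ in $B_{r+\delta}$ and at most $f^j$ in the rest of $B_{r+2\delta}$. So it is a competitor for $f^j$ in $B_{r+2\delta}$. The gradient of $\psi_i$ contributes to its energy only where $|f^j-f|>\psi_i>0$, and this set has vanishing measure. Therefore
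\[
\limsup_j\int_{B_r^+}|\nabla f^j|^2\le\int_{B_r^+}|\nabla\tilde f|^2+C\int_{B^+_{r+2\delta}\setminus B_r}|\nabla f|^2 .
\]
Letting $\delta\to0$, we see that $f$ is minimizing and that the convergence is strong.

Now let $f\not\equiv0$ be minimizing with polynomial growth. Let $E(r)=\int_{B_r^+}|\nabla f|^2$ and $H(r)=\int_{r\Sp^2_+}|f|^2$. The variations $(1+s\phi)f_i$ and $f(x+s\phi(x)x)$ give
\[
E=\int_{r\Sp^2_+}f\cdot\partial_rf,\qquad rE'=E+2r\int_{r\Sp^2_+}|\partial_rf|^2 .
\]
As in \cite{TVZ,DTe}, the frequency $N=rE/H$ is then non-decreasing, it is constant only for homogeneous pairs, and $rH'/H=2+2N$. The growth assumption gives $\gamma:=N(\infty)<\infty$. By compactness, a normalized blow-down $f^\infty$ is a non-zero minimizing pair, homogeneous of degree $\gamma$.

A non-negative homogeneous harmonic function in $\R^3_+$ has degree at most $1$, and degree $1$ only if it is a multiple of $t$. If $\gamma=1$, both traces of $f^\infty$ vanish, and adding a small bump to a non-zero component lowers the energy. Hence $\gamma<1$. Applying Lemma \ref{lemma_SZ} to $f^\infty$, with $\eta=|x|^{1/2-\gamma}\phi(\e\log|x|)$, $\phi\in C_c^\infty(\R)$ and $\e\to0$, we get
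\[
\int_{\Sp^2_+}\mathcal A(f^\infty_1)+\mathcal A(f^\infty_2)\le\Big(\gamma-\frac12\Big)^2\int_{\Sp^2_+}|\nabla_yf^\infty|^2 .
\]
By Lemma \ref{lemma_cone}, $\gamma\le1/2$. So $N\le1/2$ at all radii, $H(r)\le r^3H(1)$ for $r\ge1$, and subharmonicity gives the claim.
\end{proof}

\section{Minimizers of rank one}\label{sec_rk1}

\begin{proposition}\label{prop_rk1}
If $U$ is proper and has rank one, then $\G\equiv0$.
\end{proposition}

In this section $U=(u,v)$ is as in Lemma \ref{lemma_red}, so its blow-downs are of the form $(e\cdot x,0)$ with $|e|=1$. Given orthonormal coordinates $(y,t)$, we set
\[
V:=t-u,\qquad\D=\D[U]:=\chi_\Omega|\nabla V|^2+|\nabla v|^2 .
\]
Since $|\nabla U|^2+\chi_\Omega=\D[U]+2\partial_tu$ a.e., for any pair $(u,v)$, the function $U$ minimizes $\int\D$ under compactly supported perturbations. By Lemma \ref{lemma_bound}, $\D$ is bounded and
\begin{equation}\label{eq_mono}
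\partial_tV\ge0 .
\end{equation}

\subsection{Flat minimizers}
Let $C_r=\{|y|<r,\ |t|<r\}$. In the next two lemmas we assume that
\begin{equation}\label{eq_flat}
|V|+v\le\e\quad\text{in }C_4,
\end{equation}
with $\e$ small. In particular $K\cap C_4\subset\{|t|\le\e\}$. We first observe that
\begin{equation}\label{eq_cacc}
\int_{C_2}\D\le C\e^2 .
\end{equation}
For $\nabla v$ this follows from subharmonicity. For $\nabla V$, replace $V$ by $\med(-\e\psi,V,\e\psi)$ and keep $v$, where $\psi\ge0$ is a cut-off with $\psi=0$ in $C_2$ and $\psi=1$ outside $C_3$. Minimality gives $\int_{\{|V|>\e\psi\}}\chi_\Omega|\nabla V|^2\le C\e^2$, and $\nabla V=0$ a.e.\ in the rest of $C_2$.

A triple $g=(m,\rho,\hat v)\in H^1(C_2,[-\e,\e]^3)$ is \emph{admissible} if $\rho\ge0$, $\hat v\ge0$ and $\rho\hat v=0$ in the strip $\{|t|<6\e\}$. We associate with it the function $U_g:=(t-V_g,\hat v)$, where
\[
V_g:=m+\med(-\rho,t-m,\rho)\quad\text{if }|t|<6\e,\qquad V_g:=m+\sgn(t)\rho\quad\text{if }|t|\ge6\e .
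\]
Thus $U_g$ vanishes on the slab $\{|t-m|<\rho\}$, and $V_g=m\pm\rho$ elsewhere. In particular $\D[U_g]\le2|\nabla g|^2$. Outside the strip, $U$ itself corresponds to the triple $g^0=(m^0,\rho^0,v)$, where
\[
m^0=\tfrac12\big(V(y,t)+V(y,-t)\big),\qquad\rho^0=\tfrac12\big(V(y,|t|)-V(y,-|t|)\big)\ge0 .
\]
This triple is almost segregated. Indeed, set
\[
\underline v=\min\{v(y,t),v(y,-t)\},\qquad\mu=\min\{\rho^0,\underline v\},\qquad q=\mu+|v(y,t)-v(y,-t)| .
\]
If the segment $\{y\}\times[-\theta,\theta]$ meets $K$, then $\underline v(y,\theta)\le\int_{-\theta}^\theta|\partial_tv|\,dt$. If it does not, then $|\partial_tV|^2\le\D$ along it. Hence, in both cases,
\begin{equation}\label{eq_q}
q(y,\theta)^2\le C\theta\int_{-\theta}^\theta\D(y,t)\,dt .
\end{equation}

\begin{lemma}\label{lemma_glue}
Let $6\e\le\theta<1\le r<r'\le2$, and let $g$ be admissible, with $U_g=U$ outside $C_r\cup\{|t|<\theta\}$. Then, with $\Sigma=\{r<|y|<r',\ |t|<\theta\}$,
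\[
\int_{C_r}\D\le\int_{C_r}\D[U_g]+C\int_\Sigma|\nabla g|^2+\frac{C\e^2\theta}{(r'-r)^2}.
\]
\end{lemma}
\begin{proof}
For $i=1,2,3$, let $\psi_i=\psi_i(|y|)$ grow linearly from $0$ to $3\e$ on the $i$-th third of $[r,r']$ and be locally constant elsewhere. Let $V^\pm$ be defined as $V_g$, with $m\pm\psi_2$ in place of $m$, so that $V^-\le V_g\le V^+$. Define $\tilde U=(t-\tilde V,\tilde v)$ by
\[
\tilde V=\med(V^-,V,V^+),\qquad\tilde v=\med(\hat v-\psi_1,v,\hat v+\psi_3).
\]
Then $\tilde U=U_g$ in $C_r$ and $\tilde U=U$ outside $C_r\cup\Sigma$. Where $\psi_3=0$, the function $\tilde v$ vanishes on the slabs of $V^\pm$; where $\psi_3>0$, we have $\tilde V=V$. Where $\psi_2>0$, the function $\tilde v$ vanishes on $K$; where $\psi_2=0$, we have $\tilde V=V_g$. So $\tilde v$ vanishes on every part of $K$ or of the slabs that is used in $\tilde V$. Consequently
\[
\D[\tilde U]\le\D+C|\nabla g|^2+C\e^2(r'-r)^{-2}\quad\text{a.e.\ in }\Sigma,
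\]
and the claim follows from minimality.
\end{proof}

\begin{lemma}\label{lemma_strip}
There are $C$ and $\alpha\in(0,1)$ such that $\int_{C_1}\D^{3/2}\le C\e^{2+\alpha}$.
\end{lemma}
\begin{proof}
Let $e(\theta,r)$ be the integral of $\D$ over $\{|y|<r,\ |t|<\theta\}$. Take $L\ge2$ and $6\e\le\theta<1/L$. Let $\zeta(t)\in[0,1]$ be even, equal to $1$ for $|t|\le\theta$ and to $0$ for $|t|\ge L\theta$, with $|\zeta'|\le2/(L\theta)$. Define
\[
g=\big(m^0,\ \rho^0-\zeta\mu,\ v-\zeta(v-\underline v+\mu)\big)\quad\text{for }|t|\ge\theta .
\]
For $|t|<\theta$ let $g(y,t)$ be the value of $(m^0,\rho^0-\mu,\underline v-\mu)$ at $(y,2\theta-|t|)$. Then $g$ is admissible and $U_g=U$ for $|t|\ge L\theta$. For $\theta<|t|<L\theta$ we have
\[
q(y,t)^2\le2q(y,\theta)^2+CL\theta\int_{\theta<|s|<L\theta}\D(y,s)\,ds .
\]
Together with \eqref{eq_q} this gives, with $C$ independent of $L$,
\[
\int_{\{|y|<r',\,|t|<L\theta\}}|\nabla g|^2\le C\big(e(L\theta,r')-e(\theta,r')\big)+\frac CL\,e(\theta,r').
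\]
By Lemma \ref{lemma_glue}, applied with $L\theta$ in place of $\theta$, there is $C_0$ independent of $L$ such that
\[
e(\theta,r)\le C_0\big(e(L\theta,r')-e(\theta,r)\big)+\frac{C_0}L\,e(L\theta,r')+\frac{C_0\e^2L\theta}{(r'-r)^2}.
\]
Fixing $L\ge2C_0$, we find $\lambda<1$ with $e(\theta,r)\le\lambda\,e(L\theta,r')+C\e^2\theta(r'-r)^{-2}$. We iterate with $\theta_i=L^i\theta$, $r_0=1$ and $r_{i+1}=r_i+c\,\theta_i^{1/4}$, as long as $\theta_{i+1}<1$; here $c$ is so small that $r_i\le2$. By \eqref{eq_cacc} we obtain $e(\theta,1)\le C\e^2\theta^{2\alpha}$ for some $\alpha\in(0,\frac12)$. Finally take $\theta=\sqrt\e$. In the strip $\D$ is bounded, and outside it $\D\le C\e$ by interior estimates.
\end{proof}

\subsection{The linearized problem and the growth at infinity}

\begin{lemma}\label{lemma_limit}
Let $U_j$ be rescalings of $U$, each written in its own orthonormal coordinates. Suppose that $\e_j\to0$ and that $(V_j,v_j)/\e_j$ is locally uniformly bounded. Then a subsequence converges, locally smoothly in $\{t\ne0\}$, to
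\[
\big(m+\sgn(t)\rho,\ v_e+v_o\big),
\]
where $m,\rho,v_e$ are even in $t$ and $v_o$ is odd. The functions $m$ and $v_o$ are harmonic in $\R^3$, and $(\rho,v_e)$ is a minimizing pair.
\end{lemma}
\begin{proof}
The convergence follows from harmonicity, and by \eqref{eq_cacc} the limit has locally finite energy up to $\{t=0\}$. Clearly $\rho\ge0$ and $|v_o|\le v_e$. We integrate \eqref{eq_q} in $y$, pass to the limit and then let $\theta\to0$. This gives $v_o=0$ and $\rho v_e=0$ on $\{t=0\}$. In particular $v_o$ is harmonic. Let $g_\infty=(m,\rho,v_e+v_o)$.

Let $(\tilde m,\tilde\rho,\tilde v_e)$ be even, locally bounded and in $H^1_{loc}$, with $(\tilde\rho,\tilde v_e)$ segregated. Assume that it agrees with $(m,\rho,v_e)$ outside a compact set, which by scaling we may take inside $C_1$. Set $\tilde v=(\tilde v_e+v_o)^+$ and $\tilde\mu=\min\{\tilde\rho,\tilde v\}$. Let $\zeta_\theta(t)$ be a standard cut-off, equal to $1$ for $|t|\le\theta/2$ and to $0$ for $|t|\ge\theta$. Since $\tilde\mu$ has zero trace, Hardy's inequality shows that
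\[
\tilde g_\theta:=(\tilde m,\ \tilde\rho-\zeta_{\theta/2}\tilde\mu,\ \tilde v-\zeta_{\theta/2}\tilde\mu)\to(\tilde m,\tilde\rho,\tilde v)\quad\text{in }H^1(C_2)\text{ as }\theta\to0 .
\]
For large $j$, the triple $g_j=\e_j\tilde g_\theta+(1-\zeta_\theta)(g_j^0-\e_jg_\infty)$ satisfies the assumptions of Lemma \ref{lemma_glue}, with $r=1$, $r'=2$ and $\e$ a fixed multiple of $\e_j$. Its second term is $o(\e_j)$ in $C^1$. We divide by $\e_j^2$, let $j\to\infty$ and then $\theta\to0$. The mixed terms vanish by parity, and we get
\[
\int_{C_1}|\nabla m|^2+|\nabla\rho|^2+|\nabla v_e|^2\le\int_{C_1}|\nabla\tilde m|^2+|\nabla\tilde\rho|^2+|\nabla\tilde v_e|^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lemma_growth}
There are orthonormal coordinates in which, for every $\beta>1/2$,
\[
|V|+v\le C_\beta R^\beta\quad\text{in }B_R,\qquad R\ge1 .
\]
\end{lemma}
\begin{proof}
Let $\omega(R)=\min_{|e|=1}\sup_{B_R}(|u-e\cdot x|+v)$ and $\Theta(R)=\sup_{r\ge R}\omega(r)/r$. Then $\Theta>0$ and $\Theta(R)\to0$. The optimal directions at the radii $r$ and $2r$ differ by at most $C\Theta(r)$. We claim that there is $C$ such that, for every $L\ge1$,
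\begin{equation}\label{eq_claim1}
\limsup_{R\to\infty}\frac{\omega(LR)}{R\,\Theta(R)}\le CL^{1/2}.
\end{equation}
Let $R_j\to\infty$ and $\e_j=\Theta(R_j)$. Write $U_j=U_{R_j}$ in coordinates in which $e_t$ is optimal at the radius $R_j$. Then $|V_j|+v_j\le C\e_jr\log(2r)$ in $B_r$ for $r\ge1$, so Lemma \ref{lemma_limit} applies. By Liouville's theorem, $m$ is an affine function of $y$ with bounded coefficients. By Proposition \ref{prop_seg}, $\rho+v_e\le CL^{1/2}$ in $B_{2L}$. By \eqref{eq_mono} we have $V_j(y,-1)\le V_j(y,t)\le V_j(y,1)$ for $|t|\le1$, and $v_j$ is subharmonic. Hence, for large $j$,
\[
|V_j-\e_j\nabla m\cdot x|+v_j\le CL^{1/2}\e_j\quad\text{in }B_L .
\]
Choosing $e$ parallel to $e_t-\e_j\nabla m$, a vector of length $1+O(\e_j^2)$, we obtain \eqref{eq_claim1}.

Given $\beta\in(\frac12,1)$, we fix $L$ large. Then \eqref{eq_claim1} gives $\Theta(LR)\le L^{\beta-1}\Theta(R)$ for large $R$, and so $\Theta(R)\le C_\beta R^{\beta-1}$. The optimal directions converge at the same rate, and we take their limit as $e_t$.
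\end{proof}

It remains to remove the loss in the exponent.

\begin{proof}[Proof of Proposition \ref{prop_rk1}]
We use the coordinates of Lemma \ref{lemma_growth}. Let $f=(V,v)$ and
\[
E(r)=\int_{B_r}\D,\qquad H(r)=\int_{\partial B_r}|f|^2,\qquad I(r)=\int_{\partial B_r}f\cdot\partial_rf .
\]
\emph{Step 1. $I$ is close to $E$.} The matrix $T$ of (P1) satisfies $Te_t=-2\chi_\Omega\nabla V+O(\D)$. We test $\dive(Te_t)=0$ with $V$ in $B_r$, and we use $\int_{B_r}|\nabla v|^2=\int_{\partial B_r}v\,\partial_rv$. For a.e.\ $r$ we get
\[
|I-E|\le C\int_{B_r}\D^{3/2}+C\int_{\partial B_r}|V|\,\D+\frac1r\int_{K\cap\partial B_r}t^2 .
\]
The rescaling $U_{2R}$ satisfies \eqref{eq_flat} with $\e=C_\beta R^{\beta-1}$. By \eqref{eq_cacc} and Lemma \ref{lemma_strip}, the mean of $|I-E|$ on $(R,2R)$ is at most $CR^3\e^{2+\alpha}$. We choose $\beta$ so close to $1/2$ that $\kappa:=(2+\alpha)(1-\beta)-1>0$. Then $\delta(r):=r^{-2}|I-E|$ satisfies, for large $R$,
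\begin{equation}\label{eq_err}
\int_R^\infty\delta(r)\,\frac{dr}r\le C_1R^{-\kappa}.
\end{equation}

\emph{Step 2. A frequency function.} Integrating $\partial_tu$ by parts, we find $|B_1|(W(0,r)-1)=r^{-3}E-r^{-4}H$. Since $W\le1$, we have $rE\le H$. Where $H>0$, set
\[
G=r^{-3}H,\qquad N=rE/H\in[0,1],\qquad\tilde N=rI/H .
\]
Then $r(\log G)'=2\tilde N-1$. By the Cauchy--Schwarz inequality, the right-hand side of \eqref{eq_weiss} is at least $2r^{-5}H(\tilde N-1)^2$. This gives
\[
rN'\ge2(\tilde N-1)(\tilde N-N)\ge-2|\tilde N-N| .
\]
Since $|\tilde N-N|=\delta/G$, on the set $\{G\ge1\}$ we have
\begin{equation}\label{eq_freq}
rN'\ge-2\delta,\qquad|r(\log G)'-(2N-1)|\le2\delta .
\end{equation}
Suppose that $G(R)\ge2$ and $N(R)\ge\frac12+3C_1R^{-\kappa}$ for some large $R$. By \eqref{eq_err} and \eqref{eq_freq}, for $r\ge R$ and as long as $G\ge1$,
\[
N(r)\ge\tfrac12+C_1R^{-\kappa},\qquad G(r)\ge\tfrac32\,(r/R)^{2C_1R^{-\kappa}} .
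\]
So these inequalities hold for all $r\ge R$, which contradicts Lemma \ref{lemma_growth}. Hence $r(\log G)'\le6C_1r^{-\kappa}+2\delta$ at almost every large $r$ with $G(r)\ge2$. By \eqref{eq_err}, $G$ is bounded, and therefore $E(r)\le Cr^2$.

\emph{Conclusion.} We list $t$ as the first coordinate and regard $U$ as $(u,v,0)$. In $\Omega$ we then have
\[
\dist(\nabla U,\Sym)^2\le|\nabla U-e_1\otimes e_1|^2=\D .
\]
Proposition \ref{prop_stab}, with the logarithmic cut-off between $B_R$ and $B_{R^2}$, gives $\int_{\Omega\cap B_R}\G\le C/\log R$.
\end{proof}

\section{Minimizers of rank two}\label{sec_rk2}

\begin{proposition}\label{prop_rk2}
If $U$ is proper and has rank two, then $\G\equiv0$.
\end{proposition}

In this section $U=(U',v)$, with $U'=(u_1,u_2)$, and the constants may depend on $U$. We may assume that $AA^T=\diag(a_1^2,a_2^2,0)$, with $a_1\ge a_2>0$ and $a_1+a_2=1$. Each blow-down is then equal to $A_0x$, with $A_0=\diag(a_1,a_2,0)$, in a suitable orthonormal frame of the domain. Given any frame, we write $\nabla'=(\partial_1,\partial_2)$ and
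\[
h:=1-\partial_1u_1-\partial_2u_2,\qquad\theta:=\partial_1u_2-\partial_2u_1,\qquad Z:=\curl(u_1,u_2,0)=(-\partial_3u_2,\partial_3u_1,\theta).
\]
By Lemma \ref{lemma_bound}, $h\ge0$. Since $U'$ is harmonic,
\begin{equation}\label{eq_system}
\dive Z=0,\qquad\curl Z=-\nabla h\qquad\text{in }\Omega .
\end{equation}
For $x\in\Omega$ let $d(x)=\dist(x,K)$. For $z\in\partial\Omega$ we fix $r(z)$ such that $W(z,r(z))=3/4$. Finally, $\mathcal C$ is the set of all the limits of rescalings $U_{z,r}$ with $z\in\partial\Omega$, written in arbitrary frames.

\subsection{Local estimates}

\begin{lemma}\label{lemma_geom}
The following properties hold.
\begin{enumerate}[\quad\rm(i)]
\item Each $U^*\in\mathcal C$ is a half-space solution, or has linear blow-downs with singular values $a_1,a_2,0$. In both cases $\Omega_{U^*}$ is connected.
\item For every $L$, the functions $U_{z,r(z)}$ and their free boundaries are smooth in $B_L$, uniformly in $z\in\partial\Omega$. In particular $|K\cap B_s(z)|\ge cs^3$ for $s\le r(z)$, and $r(z')$ is comparable to $r(z)$ if $|z'-z|\le Lr(z)$.
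\item If $F$ is harmonic in $\Omega$, then for every $r\ge1$
\[
\|F\|_{L^2(\Omega\cap B_r)}\le C\|d\,\nabla F\|_{L^2(\Omega\cap B_{r+C})}+Cr^{3/2}\sup_{B_{r+C}\cap\{d\ge1\}}|F| .
\]
The same holds for all the rescalings $U_R$, with the same constant.
\item $\fint_{B_R}|\nabla v|^2\le CR^{-7/4}$ for $R\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $U^*$ is not a half-space solution, let $A^*x$ be one of its blow-downs. By (P5), $A^*(A^*)^T\le AA^T$, while $\|A^*\|_*\ge1=\|A\|_*$. So $A^*$ and $A$ have the same singular values. On large annuli the zero set of $U^*$ is then close to a line, so one component of $\Omega_{U^*}$ has density one at infinity. If $\Omega'$ is another component, the function $\phi=|U^*|\chi_{\Omega'}$ is subharmonic, and the mean value inequality gives $\sup_{B_R}\phi\le o(1)\sup_{B_{2R}}\phi$. As $\phi$ grows at most linearly, $\phi\equiv0$, a contradiction.

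(ii) Every limit of functions $U_{z,r(z)}$ has $W(0,1)=3/4$, so it is proper. The uniform smoothness follows from (P2) and (P4). It implies $r(z')\ge c_Lr(z)$, and the opposite bound follows by exchanging $z$ and $z'$.

(iii) We claim that every $x\in\Omega$ is joined to a point at distance $2d(x)$ from $K$ by a curve of length at most $Cd(x)$, along which $d\ge d(x)/C$. Otherwise, rescale a sequence of counterexamples by $d(x)$ around a nearest point of $K$, and let $U^*\in\mathcal C$ be a limit. By (P1), $U^*\neq0$ at some point within distance $1/2$ of the limit of $x$. By (i), a curve in $\Omega_{U^*}$ joins this point to the center of a ball of radius $3$ contained in $\Omega_{U^*}$. This provides the required curve for the terms of the sequence far enough, a contradiction.

We now follow the usual proof of the weighted Poincar\'e inequality (cf.\ \cite{BS}). Let $x\in\Omega\cap B_r$ with $d(x)<1$. Concatenating such curves until $d\ge1$, we get a curve $\gamma$ from $x$ to some $\bar x\in B_{r+C}\cap\{d\ge1\}$, whose arc length satisfies $s\le Cd(\gamma(s))$. The mean value inequality for $|\nabla F|$ along $\gamma$ gives
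\[
|F(x)-F(\bar x)|\le C\int_{\{z\in B_{r+C}:\ |z-x|\le Cd(z)\}}\frac{|\nabla F(z)|}{d(z)^2}\,dz .
\]
Integrated against a non-negative $\phi\in L^2$, the right-hand side is at most $C\int d\,|\nabla F|\,\mathcal M\phi$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. The claim follows by duality.

(iv) Suppose $v\not\equiv0$ and let $\Theta(R)=\sup_{r\ge R}r^{-1}\sup_{B_r}v$. Any limit of $v(Rx)/(R\,\Theta(R))$, as $R\to\infty$, is non-negative, locally bounded and harmonic outside a line. So it is a constant, at most $1$. By subharmonicity, $\Theta(LR)\le9\,\Theta(R)/L$ for each fixed $L$ and large $R$. Thus $v\le CR^{1/8}$ in $B_R$, and Caccioppoli's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{lemma_local}
The following estimates hold in any frame, with constants independent of the frame.
\begin{enumerate}[\quad\rm(i)]
\item For $z\in\partial\Omega$ and $r=r(z)$,
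\[
\sup_{\Omega\cap B_{2r}(z)}(h^2+|Z|^2)\le\frac C{r^3}\int_{\Omega\cap B_{3r}(z)}h^2+|Z|^2+|\nabla v|^2 .
\]
\item For every $\delta>0$ there are $\delta_1>0$ and $C_\delta$ with the following property. Let $x\in\Omega$ and let $z\in\partial\Omega$ be a nearest point. If $d:=d(x)\ge\delta r(z)$ and $h(x)\le\delta_1$, then
\[
d^2|\nabla(h,\theta)(x)|^2\le\fint_{B_{d/2}(x)}\delta|Z|^2+C_\delta\big(d^2\G+|\nabla v|^2\big).
\]
\item For every $\delta',\delta_1>0$ there is $L\ge5$ with the following property. Let $x\in\Omega$ and $s>0$ be such that $\fint_{B_{s'}(x)}h\chi_\Omega\le\delta_2:=a_2\delta_1/2$ for all $s'\in[s,Ls]$. Then
\[
|\{h>\delta_1\}\cap\Omega\cap B_{5s}(x)|\le\delta's^3\qquad\text{or}\qquad s^3\le L\int_{\Omega\cap B_{Ls}(x)}s^2\G+|\nabla v|^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Rescale so that $r=1$. The functions $\hat h=1-\dive U$ and $\hat Z=\curl U$ solve \eqref{eq_system} and differ from $h$ and $Z$ by $O(|\nabla v|)$. The function $\phi=\hat h^2+|\hat Z|^2$ is subharmonic in $\Omega$. On $\partial\Omega$,
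\[
\hat h=\tfrac12|\xi-\nu|^2,\qquad\hat Z=\nu\times\xi,\qquad\phi=2\hat h .
\]
By Lemma \ref{lemma_geom}(ii), $|\nabla\hat h|\le C$, and the tangential gradient of $\hat h$ is at most $C\sqrt\phi$. Since $\hat Z\cdot\nu=0$, equation \eqref{eq_system} gives $|\hat Z\cdot\partial_\nu\hat Z|\le C|\hat Z|^2+|\nabla\hat h\cdot(\nu\times\hat Z)|\le C\phi$. Thus $|\partial_\nu\phi|\le C\phi$, and Moser's iteration yields $\sup_{\Omega\cap B_2}\phi\le C\int_{\Omega\cap B_3}\phi$. The same bound holds for $|\nabla v|^2$, by boundary regularity for the Dirichlet problem.

(ii) Suppose that the claim fails with $\delta_1=1/j$ and $C_\delta=j$, for every $j$. We rescale so that $d=1$ and omit the index $j$. Up to a translation, the rescalings converge to some $U^*\in\mathcal C$, smoothly in $B_1(x)$. Since $r(z)\le1/\delta$, $U^*$ is not a half-space solution. We have $h^*\ge0$ and $h^*(x)=0$. So $h^*$ vanishes in $B_1(x)$, and then in the connected set $\Omega_{U^*}$. As in \eqref{eq_equality}, $\nabla U^*=\diag(N^*,0)$ with $N^*$ symmetric and non-negative. If $N^*e\cdot e$ vanished at a point of $B_1(x)$ for some $e\neq0$, it would vanish identically, against Lemma \ref{lemma_geom}(i). So $N^*>0$ in $B_1(x)$.

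Let $\kappa=|\nabla(h,\theta)(x)|$, which is positive and tends to zero. By assumption $\int_{B_{1/2}(x)}\G=o(\kappa^2)$. By interior estimates, $Z=O(\kappa)$ and $\nabla v=o(\kappa)$ in $B_{1/4}(x)$, together with their derivatives. In this ball let $\tan\vartheta=\theta/(1-h)$, so that $\vartheta=\theta+o(\kappa)$. If $R_\vartheta$ is the plane rotation of angle $\vartheta$, then $R_{-\vartheta}\nabla U'=(N,b)$, where $N$ is symmetric and uniformly positive and the column $b$ is $O(\kappa)$. The matrix
\[
\begin{pmatrix}N&b\\b^T&b^TN^{-1}b\end{pmatrix}=\begin{pmatrix}\mathrm{Id}\\b^TN^{-1}\end{pmatrix}(N,b)
\]
belongs to $\Sym$, and the first factor on the right is an isometry up to $O(\kappa^2)$. Since $M\mapsto\sqrt{M^TM}$ is Lipschitz, this matrix equals $S+o(\kappa)$. Hence, uniformly in $B_{1/4}(x)$,
\[
\Tr S=1-h+o(\kappa),\qquad Se_1=\nabla u_1+\theta\nabla u_2+o(\kappa),\qquad Se_2=\nabla u_2-\theta\nabla u_1+o(\kappa).
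\]
By \eqref{eq_trace} and the first relation, the harmonic function $h$ is within $o(\kappa)$ of a constant in $L^2$, so $\nabla h(x)=o(\kappa)$. Let $\theta^*$ be a limit of $\theta/\kappa$. Taking the distributional curl of the other two relations, we get $\nabla\theta^*\times\nabla u_i^*=0$ for $i=1,2$. Since $N^*>0$, this forces $\nabla\theta^*=0$. So $\kappa=o(\kappa)$, a contradiction.

(iii) Suppose that the claim fails with $L=j$, for every $j$, and rescale so that $x=0$ and $s=1$. If $d(0)\to\infty$ along a subsequence, then $\nabla U$ converges locally uniformly to a constant. So $h$ converges to a constant not larger than $\delta_2$, and the first alternative holds for large $j$.

Otherwise the rescalings converge to a translate $U^*$ of an element of $\mathcal C$, with $\fint_{B_{s'}}h^*\chi_{\Omega_{U^*}}\le\delta_2$ for every $s'\ge1$. Since the second alternative fails, $v^*=0$ and, by \eqref{eq_trace}, $\|\nabla U^*\|_*$ is locally constant in $\Omega_{U^*}$. We show that $h^*\le\delta_1/2$ in $\Omega_{U^*}$; by (P2) the first alternative then holds for large $j$, a contradiction. If $U^*$ is affine or a half-space solution, then $h^*$ is a constant, at most $2\delta_2\le\delta_1/2$. If not, $U^*=O\nabla w$ by Lemma \ref{lemma_equality}. Then $h^*\chi_{\Omega_{U^*}}=\Tr(GD^2w)$, where $G\ge0$ is the symmetric part of $\mathrm{Id}-O$. The field $\nabla w=O^TU^*$ takes values in a plane. If $\Pi$ is the orthogonal projection on it, then $D^2w\le\Pi$. By Lemma \ref{lemma_geom}(i), every limit of the means of $D^2w$ on large balls is at least $a_2\Pi$. Therefore $h^*\le\Tr(G\Pi)\le\delta_2/a_2=\delta_1/2$.
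\end{proof}

\subsection{Decay of the excess}
Given a frame and a number $\tau\in[0,a_2]$, we set
\[
F:=(h-\tau,\theta),\qquad\D_\tau:=\chi_\Omega\big(|F|^2+|\partial_3U'|^2\big)+\tau\chi_K .
\]
The excess is
\[
X(R):=\min\fint_{B_R}\D_\tau+\Big(\fint_{B_R}\chi_K\Big)^2+R^{-3/2},
\]
where the minimum is over all frames and all $\tau\in[0,a_2]$. By (P2), $X(R)\to0$. In the optimal frames, any limit of $\nabla U_R$ has the form $\diag(N,0)$, with $N$ symmetric, $N^2=\diag(a_1^2,a_2^2)$ and $\Tr N\ge1-a_2$. Hence $U_R\to A_0x$ and $\tau\to0$ as $R\to\infty$.

We note that, whenever $U_R$ is close to $A_0x$ in $B_2$,
\begin{equation}\label{eq_G}
\int_{\Omega\cap B_{R/2}}\G\le\frac C{R^2}\int_{B_{2R}}\D_\tau+|\nabla v|^2 .
\end{equation}
Indeed, let $N$ be the symmetric part of $\nabla'U'$ and $N^-$ its negative part. Then
\[
\dist(\nabla U,\Sym)\le|Z|+|\nabla v|+|N^-|,\qquad2|N^-|\le\|N\|_*-\Tr N\le h\le|F|+\tau .
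\]
Moreover $N^-=0$ outside $\{|\nabla U-A_0|\ge a_2\}$. By \eqref{eq_harm} in $B_{2R}$, this set has measure at most $C|K\cap B_{2R}|$ in $B_R$. So \eqref{eq_G} follows from Proposition \ref{prop_stab}.

\begin{lemma}\label{lemma_decay}
Let $\Theta(R)=\sup_{r\ge R}X(r)$. There is $C$ such that, for every $L\ge1$,
\[
\limsup_{R\to\infty}\frac{X(LR)}{\Theta(R)}\le CL^{-2}+L^{-3/2}.
\]
\end{lemma}
\begin{proof}
Take $R_j\to\infty$ and $\e_j^2=\Theta(R_j)$. We work with $U_{R_j}$, with the optimal frame and the optimal $\tau$. We omit the index $j$ and pass to subsequences freely. The sets $K$ concentrate on the $x_3$-axis.

\emph{Step 1. Convergence away from the axis.} Consider $(h-\tau,Z)$, computed on a constant matrix close to $A_0$, as a function of the frame and of $\tau$. This is a local diffeomorphism into $\R^4$, with uniform bounds. Indeed, at $A_0$ an infinitesimal rotation $(\omega_{il})$ changes $\theta$ by $(a_1+a_2)\omega_{21}$, changes $\partial_3u_i$ by $a_i\omega_{i3}$, and does not change $h$. We apply this to the mean of $\nabla U$ on a ball of radius $r/10$ in $B_r$, far from the axis. It follows that the optimal parameters at the radii $r$ and $2r$ differ by at most $C\e$ for $r\ge1$, up to the irrelevant sign of $e_3$. A change of size $s$ in the parameters changes $(h-\tau,Z)$ by at most $Cs$, and $\fint\tau\chi_K$ by at most $s\e$. Using also Lemma \ref{lemma_geom}(iv) and $\e^2\ge R_j^{-3/2}$, we obtain for every $r\ge1$
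\begin{equation}\label{eq_bounds}
\fint_{B_r}\D_\tau\le C\e^2\log^2(2r),\qquad\fint_{B_r}\chi_K\le\e,\qquad\int_{B_r}|\nabla v|^2=o(\e^2).
\end{equation}
So $(h-\tau,Z)/\e$ converges, smoothly outside the axis, to a solution of \eqref{eq_system} which belongs to $L^2_{loc}(\R^3)$. A line has zero capacity, so \eqref{eq_system} holds across the axis. The limit is then harmonic and, by \eqref{eq_bounds}, constant. We change the frame and $\tau$ by at most $C\e$ so that this constant becomes zero. This is compatible with $\tau\ge0$ because $h\ge0$, and it preserves \eqref{eq_bounds}. By interior estimates, for all $r,s>0$,
\begin{equation}\label{eq_far}
\sup_{B_r\cap\{d\ge s\}}\big(|F|+|\nabla F|+|\partial_3U'|\big)=o(\e).
\end{equation}
Finally, by \eqref{eq_G}, $\int_{\Omega\cap B_r}\G\le C_r\e^2$.

\emph{Step 2. We have $\int_{\Omega\cap B_r}|F|^2=o(\e^2)$ for every $r$.} In this step the constants may depend on $r$. By Lemma \ref{lemma_geom}(iii) and \eqref{eq_far}, it is enough to show that
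\begin{equation}\label{eq_goal}
\lim_{s\to0}\ \limsup_{j\to\infty}\ \e^{-2}\int_{\Omega\cap B_r\cap\{d<s\}}d^2|\nabla F|^2=0 .
\end{equation}
Fix a small $\delta>0$ and let $\delta_1$ be given by Lemma \ref{lemma_local}(ii). We split the domain of integration into three sets; $z(x)$ denotes a point of $\partial\Omega$ nearest to $x$.

The first set is $\{d(x)<\delta\,r(z(x))\}$. By Lemma \ref{lemma_geom}(ii) and \eqref{eq_bounds}, the radii $r(z)$ tend to zero locally uniformly. Cover $\partial\Omega\cap B_{r+1}$ by balls $B_{r_i}(z_i)$, with $r_i=r(z_i)$ and $B_{r_i/5}(z_i)$ disjoint. By the same lemma, the balls $B_{3r_i}(z_i)$ have bounded overlap and $\sum r_i^3\le C|K\cap B_{r+2}|$. The points of the first set with $z(x)\in B_{r_i}(z_i)$ have measure at most $C\delta r_i^3$. At these points $d^2|\nabla F|^2\le C\sup_{\Omega\cap B_{2r_i}(z_i)}(h^2+\theta^2)$. By Lemma \ref{lemma_local}(i), the first set contributes at most
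\[
C\delta\Big(\int_{B_{r+2}}\big(\D_\tau+|\nabla v|^2\big)+\tau^2|K\cap B_{r+2}|\Big)\le C\delta\e^2 .
\]

The second set consists of the remaining points with $h\le\delta_1$. Integrating Lemma \ref{lemma_local}(ii), we see that it contributes at most $C\delta\e^2+CC_\delta s^2\e^2+o(\e^2)$.

The third set is contained in $\mathcal B=\{h>\delta_1\}\cap\Omega\cap B_r$. Since $d\,|\nabla F|\le C$, it suffices to show that $|\mathcal B|=o(\e^2)$. For $x\in\mathcal B$ let $s(x)$ be the largest radius $s'\le1$ such that $\fint_{B_{s'}(x)}h\chi_\Omega\ge\delta_2$. As $\tau\to0$,
\[
s(x)^3\le C\delta_2^{-2}\int_{\Omega\cap B_{s(x)}(x)}|F|^2,
\]
and in particular $s(x)\to0$ uniformly. By Vitali's lemma there are disjoint balls $B_{s_i}(x_i)$, with $s_i=s(x_i)$, such that the balls $B_{5s_i}(x_i)$ cover $\mathcal B$. We apply Lemma \ref{lemma_local}(iii) to each of them, with an arbitrary $\delta'>0$ and the corresponding constant $L'$. The balls in the first alternative cover a part of $\mathcal B$ of measure at most $C\delta'\delta_2^{-2}\e^2$. For the others, we apply Vitali's lemma to the balls $B_{L's_i}(x_i)$. Their union has measure at most
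\[
C(L')^4\int_{\Omega\cap B_{r+1}}(\sup_is_i^2)\,\G+|\nabla v|^2=o(\e^2).
\]
As $\delta'$ is arbitrary, $|\mathcal B|=o(\e^2)$. Letting $j\to\infty$, $s\to0$ and $\delta\to0$, in this order, we get \eqref{eq_goal}.

\emph{Step 3. Conservation along the axis.} Let $\lambda=1-\tau$, $\dive'U'=\partial_1u_1+\partial_2u_2$ and $\phi\in C_c^\infty(\R^3)$. Almost everywhere,
\[
|\nabla'U'|^2+\chi_\Omega=\chi_\Omega|F|^2+2\lambda\dive'U'-2\det\nabla'U'+(1-\lambda^2)(1-\chi_K).
\]
Moreover, integrating by parts,
\[
\int\dive'U'\,\partial_3\phi=\int\partial_3U'\cdot\nabla'\phi,\qquad\int\det\nabla'U'\,\partial_3\phi=\int\partial_3U'\cdot(\cof\nabla'U')\nabla'\phi .
\]
We insert these identities in $\int Te_3\cdot\nabla\phi=0$, which holds by (P1). Since $|\nabla'U'+\cof\nabla'U'-\lambda\,\mathrm{Id}|=\sqrt2\,|F|$, Step 2 gives
\[
\Big|\int\big(|\partial_3U'|^2+(1-\lambda^2)\chi_K\big)\partial_3\phi\Big|\le C\int_\Omega\big(|F|^2+|F||\partial_3U'|+|\nabla v|^2\big)|\nabla\phi|=o(\e^2).
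\]
Next, $\dive'U'=\lambda(1-\chi_K)+O(\chi_\Omega|F|)$, and $\partial_3U'/\e\to0$ weakly in $L^2_{loc}$ by Step 1. Therefore
\[
\lambda\int\chi_K\,\partial_3\phi=-\int\partial_3U'\cdot\nabla'\phi+o(\e)=o(\e).
\]
Thus the weak limits of the measures $\e^{-2}\big(|\partial_3U'|^2+(1-\lambda^2)\chi_K\big)dx$ and $\e^{-1}\chi_K\,dx$ are invariant under translations in $x_3$. By Step 1 they are supported on the axis. So they are multiples of the length measure on the axis, with constants bounded by \eqref{eq_bounds} for $r=1$. Since $\tau\le1-\lambda^2$, we conclude that, for large $j$,
\[
\int_{B_L}\D_\tau\le CL\e^2,\qquad|K\cap B_L|\le CL\e .
\]
Together with $(LR_j)^{-3/2}\le L^{-3/2}\e^2$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_rk2}]
For a large fixed $L$, Lemma \ref{lemma_decay} gives $\Theta(LR)\le L^{-5/4}\Theta(R)$ for large $R$. Hence $X(R)\le CR^{-5/4}$. We apply \eqref{eq_G} with the optimal parameters at the radius $2R$, recalling that $\G$ does not depend on the frame. By Lemma \ref{lemma_geom}(iv),
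\[
\int_{\Omega\cap B_{R/2}}\G\le CR\big(X(2R)+R^{-7/4}\big)\to0\qquad\text{as }R\to\infty.\qedhere
\]
\end{proof}

\section{Rigidity}\label{sec_rig}

\begin{proof}[Proof of Theorem \ref{theo_main_1}]
Let $U$ be a Lipschitz global minimizer. The zero function and the half-space solutions are of the form (ii). If $U=Ax+b$ is not zero, then $A\ne0$ by (P1), and $\|A\|_*\ge1$ by (P2) and (P3). If $U$ is not affine, then $\partial\Omega\neq\emptyset$ by Liouville's theorem. So, after a translation, we may assume that $U$ is proper. By Lemma \ref{lemma_equality}, it is enough to show that $\|\nabla U\|_*$ is locally constant in $\Omega$. Indeed, the matrix $O$ in that lemma satisfies $O^TO\nabla w=\nabla w$, so it is an isometry on the span of the values of $\nabla w$.

If the rank of $U$ is one or two, this follows from \eqref{eq_trace} and Propositions \ref{prop_rk1} and \ref{prop_rk2}. If the rank is three, the blow-downs vanish only at the origin, so $K$ is bounded. By the maximum principle $\Omega$ has no bounded components, so it is connected. Since $U$ is harmonic and Lipschitz near infinity, $\nabla U=A+O(|x|^{-2})$. Let $P$ be a contraction with $\Tr(PA)=\|A\|_*=1$. By Lemma \ref{lemma_bound}, the harmonic function $1-\Tr(P\nabla U)$ is non-negative in $\Omega$, and it is $O(|x|^{-2})$. A positive harmonic function outside a ball is at least $c/|x|$ at infinity. Hence $\Tr(P\nabla U)\equiv1$, and $\|\nabla U\|_*\equiv1$ in $\Omega$.

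Conversely, let $U=Ax+b$ with $\|A\|_*\ge1$, and let $\Pi$ be the orthogonal projection on the image of $A$. Then $\Pi U$ is a translate of $Ax$, so it is a global minimizer by \cite{SV2}. It has the same energy as $U$, and applying $\Pi$ does not increase the energy of a competitor. So $U$ is a global minimizer.

Finally, let $U=O\nabla w$ be as in (ii). We use a local form of the argument in \cite{SV2}. We may assume that $O$ vanishes on the orthogonal complement of the values of $\nabla w$. For a competitor $\tilde U$ in a ball, set $Y=O^T\tilde U$. Almost everywhere,
\[
|\nabla\tilde U|^2+\chi_{\{\tilde U\ne0\}}\ge\Tr\big((\nabla Y)^2\big)+\chi_{\{Y\ne0\}}\ge\Tr\big((\nabla Y)^2\big)-(\dive Y)^2+2\dive Y .
\]
The integral of the right-hand side depends only on the boundary values of $Y$. For $\tilde U=U$ both inequalities are equalities, since $Y=\nabla w$ and, by convexity, $\Delta w=\chi_{\{\nabla w\ne0\}}$. Hence $U$ is a global minimizer.
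\end{proof}

\end{document}
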